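\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\hL}{\widehat\Lambda}
\newcommand{\Kn}{\ensuremath{\mathrm{K3}^{[n]}}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Pic}{Pic}
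\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\spe}{sp}

\title[L-equivalence of very general hyperk\"ahler manifolds]{L-equivalence and Fourier--Mukai partners of very general hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a very general polarised manifold of \Kn-type of large degree is $L$-equivalent to no other manifold of \Kn-type. Consequently, for every $n\geq2$ there are arbitrarily large sets of such manifolds which are pairwise $D$-equivalent and pairwise not $L$-equivalent.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $K_0(\Var_k)$ be the Grothendieck ring of varieties over a field $k$, and let $\LL$ be the class of the affine line. Over $\CC$, this class is a zero-divisor \cite{Bor18}. Kuznetsov and Shinder proposed that derived categories account for some of the information lost by inverting it.

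\begin{definition}
Smooth projective varieties $X$ and $Y$ are \emph{$L$-equivalent} if $[X]=[Y]$ in $K_0(\Var_k)[\LL^{-1}]$. They are \emph{$D$-equivalent}, or \emph{Fourier--Mukai partners}, if $\mathcal D^b(X)\simeq\mathcal D^b(Y)$ as $k$-linear triangulated categories.
\end{definition}

\begin{conjecture}[{\cite[Conjecture 1.6]{KS18}}]\label{conj:KS}
For simply connected smooth projective varieties, $D$-equivalence implies $L$-equivalence.
\end{conjecture}

The evidence included the very general K3 surface of degree $12$, which is $L$-equivalent to its non-trivial partner \cite{HL18,IMOU20}. Abelian varieties had to be excluded \cite{Efi18,IMOU20}. Meinsma \cite{Mei25} then disproved the conjecture. For each $n\geq2$, he showed that two moduli spaces of sheaves on a K3 surface of Picard rank $1$ and degree $2n-2$, which are $D$-equivalent by \cite{ADM16}, are not $L$-equivalent. This gives one family of pairs of Picard rank $2$ in each dimension $2n$. The two members of a pair are distinguished by the order of the gluing group $G(X)=H^2(X,\Z)/(\NS(X)\oplus T(X))$.

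Our main result shows that this failure is the rule. For each $n$, it describes $L$-equivalence at the very general point of all but finitely many components of the moduli spaces of polarised manifolds of \Kn-type. We work over $\CC$.

\begin{theorem}[See Theorem \ref{thm:main}]\label{thm:A}
For every $n\geq2$ there is an integer $d_0(n)$ with the following property. Let $(X,h)$ be a very general primitively polarised manifold of \Kn-type, of any divisibility, with $h^2=2d$ and $d\geq d_0(n)$. Then every projective manifold of \Kn-type which is $L$-equivalent to $X$ is isomorphic to $X$.
\end{theorem}

Thus \emph{every} non-trivial partner of $X$ of \Kn-type violates Conjecture \ref{conj:KS}. There can be arbitrarily many of them.

\begin{theorem}[See Corollary \ref{cor:many}]\label{thm:B}
In Theorem \ref{thm:A}, suppose that $h$ has divisibility $1$, that $8\mid d$, and that $d$ has $k$ distinct odd prime factors. Then $X$ has at least $2^k$ Fourier--Mukai partners of \Kn-type, no two of which are $L$-equivalent.
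\end{theorem}

These partners move in $20$-dimensional families, and their gluing groups all have the same order.

\subsection*{Main ingredients of the proof of Theorem \ref{thm:A}}
An $L$-equivalence between very general fibres of two families holds over the function field of some cover $B$ of the base. We obstruct it by a group homomorphism
\[
\Phi\colon K_0(\Var_{\CC(B)})[\LL^{-1}]\longrightarrow\Pic(C),
\]
where $C$ is a modular curve. The quantum cohomology of a variety over $B$ splits into local factors, and some factors determine a point of $C$. We add up these points and pass to the large volume limit. The result is additive by the decomposition theorems of Iritani and Iritani--Koto \cite{Iri23,IK23}. The idea of extracting additive invariants from such factors is due to Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY25}.

We evaluate $\Phi$ on families of Picard rank $2$, using the Gromov--Witten/Noether--Lefschetz correspondence \cite{MP13,Obe22} and Oberdieck's counts of rational curves \cite{Obe18,Obe24}. The relevant structure constants are modular forms of weight $(2n+2,-2n)$. Their prototypes are the Yukawa couplings of weight $(4,-2)$ in \cite{AFGNT95,HM96}. The value of $\Phi$ is a sum of at most two cusps, and we show that these cusps remember how $\NS(X)$ is glued to $T(X)$.

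The equivalences in Theorem \ref{thm:B} come from Markman's hyperholomorphic bundles \cite{Mar24}. We use them as in \cite{KK23}, which treats fourfolds of Picard rank $1$, and \cite{MSYZ25}.

\subsection*{Open problems}
Meinsma conjectures that $L$-equivalent hyperk\"ahler manifolds are $D$-equivalent \cite{Mei25}, and has proved this for very general K3 surfaces \cite{Mei24}. Theorem \ref{thm:A} confirms it for the pairs it covers. We do not compute $d_0(n)$, and our method says nothing about a prescribed member of a family.

\begin{question}
Are there non-isomorphic, $L$-equivalent manifolds of \Kn-type with $n\geq2$ and Picard rank $1$?
\end{question}

\section{Quantum cohomology and the Grothendieck ring}

Fix a connected smooth projective variety $B$ and a connected smooth projective curve $C$.

\subsection{Quantum cohomology over a base}
Let $W$ be a connected smooth projective variety with a morphism to $B$, and put $\mathrm N_1=\mathrm N_1(W)=\Hom(\NS(W),\Z)$. We use Novikov variables $Q^\beta$ for the effective classes $\beta\in\mathrm N_1$ contracted in $B$, and linear coordinates $s$ on $\bigoplus_{k\geq2}H^{2k}(W,\CC)$. Give $Q^\beta$ degree $c_1(W)\cdot\beta$, and give the coordinates on $H^{2k}$ degree $1-k$. Let $R_W$ be the ring of finite sums of homogeneous power series in these variables.

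We write $QH(W)=H^{\ev}(W,\CC)\otimes R_W$ for the big quantum cohomology at $s$, with the Novikov variables of non-contracted classes set to zero. Quantum multiplication by a class pulled back from $B$ is the cup product.

Call an integral nef class $\eta$ \emph{admissible} if $\eta+\epsilon c_1(W)$ is ample for some $\epsilon\geq0$. In a homogeneous series, fixing $\eta\cdot\beta$ and the monomial in $s$ then leaves finitely many $\beta$. Hence $Q^\beta\mapsto u^{\eta\cdot\beta}\mathsf x^\beta$ defines an embedding
\begin{equation}\label{eq:embedding}
R_W\hookrightarrow\CC[\mathrm N_1][[u,s]].
\end{equation}
If $\eta$ is ample, its image lies in $\CC[\mathrm N_1][s][[u]]$.

\begin{lemma}\label{lem:sp}
Let $P$ be a point of the Picard scheme of $C$ over $\Frac R_W$. It extends over the target of \eqref{eq:embedding}, and its restriction to $\{u=s=0\}$ is a constant $\spe(P)\in\Pic(C)$ independent of $\eta$. If $\eta$ is ample, then $P$ extends over $\CC[\mathrm N_1][s][[u]]$ and equals $\spe(P)$ on $\{u=0\}$.
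\end{lemma}

\begin{proof}
A rational map from a regular noetherian integral $\CC$-scheme to a proper variety without rational curves is a morphism \cite[Proposition 6.2]{GLL15}. The loci in question are rational varieties, so $P$ is constant on them. Since $P$ is defined over some $R_W[1/f]$, its extensions are compatible with all homomorphisms between regular domains containing $R_W$ which restrict to the identity on $R_W$.

Let $\eta'$ be ample, and embed $R_W$ in $\CC[\mathrm N_1][v][[u,s]]$ by $Q^\beta\mapsto u^{\eta\cdot\beta}v^{\eta'\cdot\beta}\mathsf x^\beta$. Again $P$ is constant on $\{u=s=0\}$. The substitutions $v=1$ and $v=u$ show that $\eta$ and $\eta+\eta'$ give the same value. By symmetry, all ample classes give the same value, and hence so do all admissible ones.
\end{proof}

Let $\widetilde W\to W$ be the blow-up along a connected smooth $Z$ of codimension $c\geq2$, or the projectivisation of a vector bundle of rank $c\geq2$. Put $(W_1,\dots,W_c)=(W,Z,\dots,Z)$ in the first case and $(W,\dots,W)$ in the second. Let $\eta$ be ample on $W$. Its pullback is admissible on $\widetilde W$ and ample on each $W_i$. On all these varieties, specialise $Q^\beta$ to $u^{\eta\cdot\beta}$ if $\beta$ is contracted in $B$, and to $0$ otherwise.

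\begin{theorem}[{\cite[Theorem 1.1]{Iri23}, \cite[Theorem 1.7]{IK23}}]\label{thm:iritani}
Let $R=\CC[[u,\varsigma]]$, where $\varsigma$ denotes coordinates on $H^{\ev}(\widetilde W)$. There are $\varsigma_i\in H^{\ev}(W_i)\otimes R$ such that $\varsigma\mapsto(\varsigma_i)_i$ has invertible Jacobian at the origin, and there is an isomorphism of $R$-algebras
\[
(H^{\ev}(\widetilde W)\otimes R,\star_\varsigma)\simeq\prod_{i=1}^c(H^{\ev}(W_i)\otimes R,\star_{\varsigma_i}).
\]
It sends each divisor class $\xi$ pulled back from $B$ to $(\xi,\dots,\xi)$.
\end{theorem}

\begin{proof}
We explain how this form follows from the cited results. They provide an invertible change of variables and an isomorphism of quantum $D$-modules. Both depend on an additional Novikov variable $\mathfrak q$. By homogeneity their coefficients are Laurent polynomials in a root of $\mathfrak q$, so we may set this root to $1$. At $z=0$, conjugation by the $D$-module isomorphism gives the algebra isomorphism.

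For the last claim, use the compatibility with
\[
z\nabla_{\xi Q\partial_Q}=z\,\xi Q\partial_Q+\xi\star.
\]
It shows that $\xi$ is sent to $(\xi+\xi Q\partial_Q\varsigma_i)_i$. The correction terms only involve classes $\beta$ with $\xi\cdot\beta\neq0$, so they vanish under our specialisation.
\end{proof}

\subsection{An additive invariant}
Fix $n\geq2$ and the following data:
\begin{itemize}
\item a finite-dimensional vector space $V$ and a linear map $V\to\mathrm N_1(B)_\CC$, written $\Theta\mapsto\gamma_\Theta$;
\item an irreducible surface $\Sigma\subset\PP(V^*)\times\PP(V^*)$, where $\PP(V^*)$ parametrises lines in $V^*$, and a rational map $p\colon\Sigma\dashrightarrow C$.
\end{itemize}
Let $o$ be the class of a point of $B$. By hard Lefschetz, the cohomology classes $o$ and $\gamma_\Theta$ are polynomials in divisor classes. They are therefore preserved in Theorem \ref{thm:iritani}.

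\begin{definition}
Let $(A,\mathfrak m)$ be a local factor of $QH(W)$ over an algebraically closed field containing $R_W$. A \emph{frame} of $A$ is an ordered pair $(\xi_1,\xi_2)$ of independent linear forms on $\mathfrak m$, each taken up to scale, with the following property. There are $0\neq e\in A$ and non-zero linear forms $y_1,y_2$ on $V$, with values in that field, such that for all $x\in\mathfrak m$ and $\Theta\in V$,
\begin{align*}
o\,x^{2n}&=\xi_1(x)^n\xi_2(x)^n\,e,\\
\gamma_\Theta\,x^{2n+1}&=y_1(\Theta)\,\xi_1(x)^{2n+1}e\qquad\text{if }\xi_2(x)=0,\\
\gamma_\Theta\,x^{2n+1}&=y_2(\Theta)\,\xi_2(x)^{2n+1}e\qquad\text{if }\xi_1(x)=0.
\end{align*}
The frame is \emph{relevant} if the point $([y_1],[y_2])$ lies over the generic point of $\Sigma$.
\end{definition}

By unique factorisation, $A$ has at most two frames. The sum of the points $p([y_1],[y_2])$, over all relevant frames of all local factors, is a Galois-invariant divisor on $C$. Its formation commutes with field extension. Let $P_W$ be its class, a point of the Picard scheme over $\Frac R_W$, and put $\Phi(W)=\spe(P_W)$.

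\begin{theorem}\label{thm:Phi}
There is a group homomorphism $\Phi\colon K_0(\Var_{\CC(B)})\to\Pic(C)$ sending the generic fibre of each $W\to B$ to $\Phi(W)$. It satisfies $\Phi(\LL x)=\Phi(x)$.
\end{theorem}

\begin{proof}
In Theorem \ref{thm:iritani}, the string and divisor equations show that each algebra is obtained from $QH(\widetilde W)$ or $QH(W_i)$ by base change. For $W_i$, the map to $R$ factors through $\CC[\mathrm N_1][s][[u]]$. It sends $\mathsf x^\beta$ to $\exp(\varsigma_i^{(2)}\cdot\beta)$ and $s$ to $\varsigma_i^{(\geq4)}$, where superscripts denote cohomological degree. For $\widetilde W$, it factors in the same way through \eqref{eq:embedding}.

These maps are injective on $R_{W_i}$ and $R_{\widetilde W}$, because the Jacobian is invertible and distinct exponentials are linearly independent over polynomials. Therefore $P_{\widetilde W}=\sum P_{W_i}$ over $\Frac R$. Evaluating at the closed point of $R$ and applying Lemma \ref{lem:sp}, we get
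\begin{equation}\label{eq:additive}
\Phi(\widetilde W)=\sum_i\Phi(W_i).
\end{equation}

If $Z$ does not dominate $B$, then $o=0$ in $QH(Z)$, so $\Phi(Z)=0$. By weak factorisation \cite{AKMW02}, $\Phi(W)$ depends only on the generic fibre. The group $K_0(\Var_{\CC(B)})$ is generated by smooth projective varieties, subject to the relations $[\mathrm{Bl}_ZW]-[E]=[W]-[Z]$, where $E$ is the exceptional divisor \cite{Bit04}. Each such relation has a smooth projective model over $B$, and \eqref{eq:additive} shows that $\Phi$ respects it. Finally, $\Phi(W\times\PP^1)=2\Phi(W)$ gives $\Phi(\LL x)=\Phi(x)$.
\end{proof}

\section{Modular forms attached to \Kn-lattices}

From now on $n\geq2$ is fixed. The word ``bounded'' and the notation $O(\cdot)$ refer to constants depending only on $n$, and $d$ is assumed large in terms of $n$. For lattices we follow \cite{Nik80}, and we write $A_L=L^*/L$.

\subsection{Gluings}
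A \emph{\Kn-datum} is a pair $(\Lambda,\pm\theta)$, with $\theta\in A_\Lambda$, which is isometric to
\[
\bigl(\Lambda_{\mathrm{K3}}\oplus\Z\delta,\ \pm\delta/(2n-2)\bigr),\qquad\delta^2=2-2n.
\]
For $x\in\Lambda^*$, define $r(x)\in\{0,\dots,n-1\}$ by $x\equiv\pm r(x)\theta$.

Let $K=\Z h\oplus\Z w$ be the orthogonal sum with $h^2=-w^2=2d$, and put $F_\pm=h\pm w$. For $\kappa\in K^*$ we write
\[
k=\kappa\cdot F_+,\qquad l=\kappa\cdot F_-,\qquad q^\kappa=q_1^kq_2^l,
\]
so that $\kappa^2/2=kl/4d$. Fix an even lattice $T$ of signature $(2,19)$.

\begin{definition}
A \emph{gluing} is a \Kn-datum $(\Lambda,\pm\theta)$ such that $\Lambda$ is an overlattice of $K\oplus T$ in which $K$ and $T$ are primitive.
\end{definition}

We assume that a gluing exists. Then $A_T$ has three generators, $d^2=O(|A_T|)$, and $T$ splits off two hyperbolic planes. The groups $(\Lambda^*\cap K_\Q)/K$ and $(\Lambda^*\cap T_\Q)/T$ embed in $A_\Lambda$. We will often use the following consequence.

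\begin{itemize}
\item[$(*)$] If $\kappa+t\in\Lambda^*$, then the classes of $\kappa$ in $A_K$ and of $t$ in $A_T$ determine each other up to subgroups of order dividing $2n-2$.
\end{itemize}

Give $\Q\oplus\Lambda_\Q\oplus\Q$ the form $(a,x,b)^2=x^2-2ab$, and put $z=(0,0,1)$. Let $\hL$ be the image of $\Z\oplus\Lambda\oplus\Z$ under the isometry $\exp(-\delta/2)$. This is the lattice introduced by Beckmann \cite{Bec23}. Its dual is
\[
\hL^*=\{(a,x,b): a\in\Z,\ x\in\Lambda^*,\ b+x\cdot\delta/2-a(n-1)/4\in\Z\}.
\]
We transport $\theta$ and $r$ to $\hL$, so $r(a,x,b)=r(x+a\delta/2)$. Note that $e^{2\pi ib}=(-1)^{r(x)}$ when $a=0$.

The lattice $T$ is primitive in $\hL$. Its complement $N$ has signature $(2,2)$, and $N_\Q$ does not depend on the gluing. Every $\lambda\in N^*$ satisfies $\lambda^2/2\in\frac1{4d}\Z$. We identify the symmetric space of $N$ with $\HH^2$ through
\[
Z(\tau,\sigma)=(1,\ \tau F_++\sigma F_-,\ 4d\,\tau\sigma),
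\]
and put $q_1=e^{2\pi i\tau}$, $q_2=e^{2\pi i\sigma}$ and $D_i=q_i\,\partial/\partial q_i$.

Let $\cS$ be the space of cusp forms of weight $21/2$ for the dual Weil representation of $T$. A form $\Theta\in\cS$ has Fourier coefficients $\Theta(m,t)=\Theta(m,-t)$, where $t\in A_T$ and $0<m\equiv-t^2/2\pmod1$.

\begin{lemma}\label{lem:independent}
Any $O(\sqrt d)$ coefficients $\Theta(m,t)$, with $m$ bounded and with distinct pairs $(m,\pm t)$, are linearly independent functionals on $\cS$.
\end{lemma}

\begin{proof}
Evaluate them on the corresponding Poincar\'e series, and conjugate the resulting matrix by $\operatorname{diag}(m^{19/4})$. By \cite[Theorem 1.4]{Bru02}, we obtain a diagonal matrix with entries $1$ or $2$, plus a matrix with entries
\[
2\pi\sum_{c\neq0}H_c\,J_{19/2}\bigl(4\pi\sqrt{mm'}/|c|\bigr).
\]
Here $|H_c|$ is at most the largest absolute value of a matrix coefficient of the Weil representation at an element with lower left entry $c$. By the formula for these coefficients \cite{Str13},
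\[
|H_c|\leq\bigl(|A_T[c]|/|A_T|\bigr)^{1/2}=O(|c|^{3/2}/d).
\]
Since $|J_{19/2}(x)|\leq x^{19/2}$, the error entries are $O(1/d)$. The matrix has size $O(\sqrt d)$, so it is diagonally dominant.
\end{proof}

\subsection{Two modular forms on $\HH^2$}
Define numbers $f(\mu,r)$ by
\begin{equation}\label{eq:f}
\sum_{m,r}f\Bigl(m-\frac{r^2}{4n-4},r\Bigr)q^m\zeta^r
=\frac{(2-\zeta-\zeta^{-1})^{n-1}}{\Delta(q)}\prod_{j\geq1}\Bigl(\frac{(1-\zeta q^j)(1-\zeta^{-1}q^j)}{(1-q^j)^2}\Bigr)^{2n-2}.
\end{equation}
The right-hand side is a Jacobi form of index $n-1$. By its theta decomposition, the $f(\mu,r)$ are the coefficients of a weakly holomorphic form of weight $-2n-21/2$ for the Weil representation of $\hL$. For $0\leq r\leq n-1$, the least $\mu$ with $f(\mu,r)\neq0$ is
\[
\mu_r=-1-r^2/(4n-4).
\]

Fix a gluing. For $\Theta\in\cS$ and $\lambda\in N^*$, put
\begin{equation}\label{eq:c}
c_\Theta(\lambda)=\sum_{\substack{t\in A_T\\ \lambda+t\in\hL^*}}\ \sum_{m>0}f\bigl(\lambda^2/2-m,\ r(\lambda+t)\bigr)\,\Theta(m,t).
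\end{equation}
These are the coefficients of the contraction $g_\Theta$ of $f$ with $\Theta$, a weakly holomorphic form of weight $-2n$ for the Weil representation of $N$. They vanish for $\lambda^2/2\leq\mu_{n-1}$. For a general $\omega\in\R_{>0}F_++\R_{>0}F_-$, put
\[
\cF_\Theta=\sum_{\substack{\lambda=(0,\kappa,b)\in N^*/\Z z\\ \kappa\cdot\omega>0}}\ \sum_{j\geq1}\frac{c_\Theta(\lambda)}{j^{2n+1}}\,e^{2\pi ijb}q^{j\kappa}.
\]
For a negative line $\ell\subset N_\R$, put
\[
R_\ell(\Theta)=\sum_{\lambda\in\ell\cap N^*}(\lambda^2/2)^n\,c_\Theta(\lambda).
\]
We call a meromorphic modular form for $\Gamma\times\Gamma$ \emph{rational} if it extends meromorphically to the product of the compactified modular curves.

\begin{lemma}\label{lem:modular}
There is a subgroup $\Gamma\subset\mathrm{SL}_2(\Z)$ of finite index such that the following hold for all $\Theta\in\cS$.
\begin{enumerate}
\item[(i)] The series $\Omega=D_1^{2n+1}D_2^{2n+1}\cF_\Theta$ is a rational modular form of weight $(2n+2,2n+2)$ for $\Gamma\times\Gamma$. Its poles in $\HH^2$ lie on the curves $\ell^\perp$. Up to a non-zero constant depending only on $n$ and $d$, its polar part along $\ell^\perp$ is $R_\ell(\Theta)(e\cdot Z)^{-2n-2}$, where $e\in\ell$ and $e^2=-2$.
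\item[(ii)] There are constants $\epsilon_i$, linear in $\Theta$, such that $y_i=D_i^{2n+1}\cF_\Theta+\epsilon_i$ are rational modular forms independent of $\omega$. The weight of $y_1$ is $(2n+2,-2n)$ and that of $y_2$ is $(-2n,2n+2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Bol's identity, the $(2n+1)$-st derivative of $g_\Theta$ is modular of weight $2n+2$. Up to a constant, $\Omega$ is the Fourier expansion at $z$ of its additive Borcherds lift. Thus (i) is \cite[Theorems 6.2 and 14.3]{Bor98}; the expansions at the cusps given there show that $\Omega$ is rational.

For (ii) it suffices to treat $y_1$. Changing $\omega$ replaces finitely many terms $x/(1-x)$ in $D_1^{2n+1}\cF_\Theta$ by $1/(1-x)$, and so only adds a constant. Take $\omega$ close to $F_+$, and put
\[
y_1=D_1^{2n+1}\cF_\Theta=\sum_{k>0}G_k(\sigma)q_1^k.
\]
Each $G_k$ is a finite linear combination of components of $g_\Theta$ evaluated at points $a\sigma+b$, with $a,b\in\Q$ and $a>0$. It is therefore modular of weight $-2n$ for some subgroup of finite index. For $\gamma\in\Gamma$, so is $G_k|\gamma-G_k$. By (i) this difference is a polynomial, so it vanishes.

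Fix $\tau$ with large imaginary part. We continue $y_1(\tau,\cdot)$ to $\HH$ by the equation $D_2^{2n+1}y_1=\Omega$. No logarithms appear, because $e\cdot Z$ is affine-linear in $\sigma$. For $\gamma$ in a finite generating set of $\Gamma$, the polynomial $y_1|\gamma-y_1$ depends holomorphically on $\tau$, and its Fourier coefficients are $G_k|\gamma-G_k=0$. Hence $y_1(\tau,\cdot)$ is modular of weight $-2n$. It is meromorphic at the cusps, and its poles are bounded by those of $\Omega(\tau,\cdot)$.

Solving $D_2^{2n+1}y=\Omega$ in weight $-2n$ with this bound on the poles is a finite linear problem over the function field of the first modular curve. It has at most one solution, and it is solvable at a Zariski dense set of points. It therefore has a rational solution of weight $(2n+2,-2n)$, which equals $y_1$.
\end{proof}

\subsection{Recovering the lattice}
Fix a subspace $V\subset\cS$ of bounded codimension. We regard $y_1$ and $y_2$ as functions with values in $V^*$, and put
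\[
\Psi_\Lambda=([y_1],[y_2])\colon\HH^2\dashrightarrow\PP(V^*)\times\PP(V^*).
\]

\begin{lemma}\label{lem:jets}
At a general point, the only linear relation among the vectors $D_1^iD_2^jy_1$ and $D_1^iD_2^jy_2$ with $i+j\leq2n+1$ is, up to scale,
\begin{equation}\label{eq:relation}
D_2^{2n+1}y_1=D_1^{2n+1}y_2.
\end{equation}
\end{lemma}

\begin{proof}
Choose $\omega$ close to $h$ with irrational slope, and order exponents by $\kappa\cdot\omega$. Let $V'\subset V$ be defined by $\epsilon_1=\epsilon_2=0$, and let $c$ be its codimension in $\cS$. Consider the grid $G=\{\kappa:k,l\in\{2,4,\dots,2M\}\}$. Choose a bounded $M$ such that no plane curve of degree at most $4n+2$ contains all but $c$ points of $G$.

There are $O(\sqrt d)$ positive exponents $\kappa\leq\max G$ with $\kappa^2/2>\mu_{n-1}$, and their coordinates $k,l$ are $O(\sqrt d)$. By $(*)$, different such $\kappa$ involve different classes $\pm t$ in \eqref{eq:c}. Lemma \ref{lem:independent} now shows that each point of $G$ is the lowest exponent of $\cF_\Theta$ for some $\Theta\in\cS$. The number of lowest exponents in a space of series is its dimension. Hence all but at most $c$ points of $G$ occur with $\Theta\in V'$.

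Suppose that there is a further relation. Then the relevant minors vanish identically, so there is such a relation over the field of series with well-ordered support. We may assume that it does not involve $D_2^{2n+1}y_1$. The lowest terms of its coefficients give a non-zero polynomial
\[
p_1(k,l)k^{2n+1}+p_2(k,l)l^{2n+1}
\]
of degree at most $4n+2$. It vanishes at the lowest exponent of every $\cF_\Theta$ with $\Theta\in V'$, contrary to the choice of $M$.
\end{proof}

In particular, $[y_1]$ is generically an immersion. By Lemma \ref{lem:modular}, the image of $\Psi_\Lambda$ is dense in an algebraic surface $\Sigma_\Lambda$.

\begin{proposition}\label{prop:rigid}
Let $\Lambda$ and $\Lambda'$ be gluings. Let $\varphi$ be a biholomorphism between connected open subsets of $\HH^2$ with $\Psi_{\Lambda'}=\Psi_\Lambda\circ\varphi$. Then $\varphi\in\mathrm{PSL}_2(\R)^2$. For one of its two lifts to $\mathrm{SO}(N_\R)$, the map $\varphi\oplus\mathrm{id}_T$ is an isometry $\hL'\to\hL$ taking $\theta'$ to $\pm\theta$.
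\end{proposition}

\begin{proof}
Primes indicate objects attached to $\Lambda'$.

\emph{Step 1: $\varphi$ is a pair of M\"obius transformations.}
Write $y_i'=u_i\cdot(y_i\circ\varphi)$ with scalar functions $u_i$. Pull back \eqref{eq:relation} and apply Lemma \ref{lem:jets} to $\Lambda'$. For some function $v$, this gives identities of operators
\[
(\varphi^*D_2)^{2n+1}\circ u_1^{-1}=vD_2^{2n+1},\qquad(\varphi^*D_1)^{2n+1}\circ u_2^{-1}=vD_1^{2n+1}.
\]
Comparing symbols gives $\varphi=(\varphi_1(\tau),\varphi_2(\sigma))$. Comparing kernels shows that, for fixed $\tau$, the functions $u_1\varphi_2^j$ with $0\leq j\leq2n$ span the polynomials of degree at most $2n$ in $\sigma$. Hence $\varphi_2$ is a M\"obius transformation and $u_1=a_1(\tau)\dot\varphi_2^{-n}$. Likewise $\varphi_1$ is a M\"obius transformation and $u_2=a_2(\sigma)\dot\varphi_1^{-n}$.

The real line is a natural boundary for a non-constant modular function, so $\varphi_i(\HH)=\HH$. Bol's identity gives
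\[
\Omega'=a_1\dot\varphi_2^{n+1}\,\Omega\circ\varphi=a_2\dot\varphi_1^{n+1}\,\Omega\circ\varphi.
\]
Thus $\Omega'=c\,\Omega|\varphi$ for a constant $c\neq0$. Comparing polar parts, we obtain
\begin{equation}\label{eq:poles}
R'_\ell=cR_{\varphi\ell}\quad\text{on $V$, for every negative line $\ell$.}
\end{equation}

\emph{Step 2: comparing coefficients.}
Regard each $R'_\ell-cR_{\varphi\ell}$ as a formal combination of the symbols $\Theta(m,\pm t)$. It has $O(\sqrt d)$ terms, with $m$ bounded. By Lemma \ref{lem:independent} and \eqref{eq:poles}, any $\operatorname{codim}V+1$ of these combinations are linearly dependent. Hence together they involve only $O(\sqrt d)$ symbols.

Let $E\subset A_T$ consist of the classes occurring in these symbols, together with all classes of order at most $M\sqrt d$. For a suitable bounded $M$, the following holds for both gluings: if $t\notin E$, then each negative line contains at most one $\lambda$ with $\lambda^2/2>\mu_{n-1}$ and $\lambda+t\in\hL^*$. Indeed, two such vectors are multiples $j_1\lambda_0$ and $j_2\lambda_0$ of one vector of $N^*$, with $j_i=O(\sqrt d)$. This forces $(2n-2)(j_1-j_2)t=0$.

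Let $\beta=\lambda+t\in\hL'^*$ with $t\notin E$ and $\mu=\lambda^2/2\in(-1,0)$. Put $r=r(\beta)$ and $\ell=\R\lambda$. The part of $R'_\ell$ involving $\pm t$ is
\[
2\mu^n\sum_mf(\mu-m,r)\,\Theta(m,t),
\]
and its largest index is $m=\mu-\mu_r>0$. It equals the corresponding part of $cR_{\varphi\ell}$. Hence there is $\tilde\lambda\in\varphi\ell$ with $\tilde\lambda+t\in\hL^*$, whose invariants $\tilde\mu,\tilde r$ satisfy
\[
\mu-\mu_r=\tilde\mu-\mu_{\tilde r},\qquad\mu^nf(\mu_r,r)=c\,\tilde\mu^nf(\mu_{\tilde r},\tilde r).
\]
If $r\neq\tilde r$, these equations determine $\mu$ in terms of $r$, $\tilde r$ and $c$. Call $\beta$ \emph{good} if $t\notin E$, $\mu\in(-1,0)$, and $\mu$ is none of these at most $n^2$ values. For good $\beta$ we get $\tilde r=r$ and $\tilde\mu=\mu$, so $\tilde\lambda=\pm\varphi\lambda$.

\emph{Step 3: there are enough good vectors.}
Consider the subgroups
\[
L_\pm=\{\beta\in\hL'^*:(\pm\varphi\oplus\mathrm{id})\beta\in\hL^*\}.
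\]
Their union contains all good vectors. On their intersection, the class $t$ has bounded order. A multiple of $z$ lies in $L_+$ if and only if it lies in $L_-$.

The vectors $\kappa=(jh+(j+1)w)/2d$ with $0\leq j<2d$ have order $2d$ in $A_K$, and their values $\kappa^2/2$ are distinct and lie in $(-1,0)$. By $(*)$, one of them gives a good vector $\beta=(0,\kappa+t,b)$. Then $\beta+z$ and $\beta+2z$ are good too. If no two consecutive ones lay in the same $L_\pm$, we would get $2z\in L_\pm$ and $2\beta\in L_+\cap L_-$, which is impossible. Therefore $z\in L_+\cap L_-$.

For each $x\in\Lambda'^*/T$, choose $\beta(x)=(1,x,b)\in\hL'^*$ with $\mu\in[-1,0)$. Here $\mu=\kappa^2/2-b$ and $b\in\frac14\Z$. Among the $4d^2$ classes $\kappa\in A_K$, only $O(d^{3/2})$ have order $O(\sqrt d)$. The number for which $kl$ has a given residue modulo $d$ is $O(\sum_{k\leq d}\gcd(k,d))=O(d^{3/2})$. By $(*)$, the set of $x$ with $\beta(x)$ good has density $1-O(d^{-1/2})$.

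Each set $\{x:\beta(x)\in L_\pm\}$ is empty or a coset of a subgroup. If neither were everything, both subgroups would have index $2$. Then $2\beta\in L_+\cap L_-$ for all $\beta=(0,x,b)\in\hL'^*$, which we have excluded. So, after changing the sign of $\varphi$, the group $L_+$ contains $z$ and every $\beta(x)$. Hence $L_+=\hL'^*$.

The two lattices have the same discriminant, so $\varphi\oplus\mathrm{id}$ is an isometry $\hL'\to\hL$. By density there is a good vector with $r=1$, and Step 2 shows that $\theta'$ is sent to $\pm\theta$.
\end{proof}

\begin{corollary}\label{cor:curve}
Let $\Gamma_\Lambda\subset\mathrm{PSL}_2(\R)^2$ be the group preserving $\Psi_\Lambda$. Its second projection is commensurable with $\Gamma$, and so defines a compactified modular curve $C_\Lambda$. The map $(\tau,\sigma)\mapsto\sigma$ induces a rational map $p\colon\Sigma_\Lambda\dashrightarrow C_\Lambda$. The gonality of $C_\Lambda$ is greater than $2$.
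\end{corollary}

\begin{proof}
By Proposition \ref{prop:rigid}, $\Gamma_\Lambda$ preserves $N$, so it contains the image of $\Gamma\times\Gamma$ with finite index. The same proposition shows that the general fibres of $\Psi_\Lambda$ are $\Gamma_\Lambda$-orbits. This gives $p$.

The lattice $N_0=\Z\oplus\langle F_+,F_-\rangle\oplus\Z$ is commensurable with $N$, with bounded indices. The lifts in Proposition \ref{prop:rigid} act trivially on the image of $\hL$ in $A_N$, which has bounded index. Hence a subgroup of bounded index in $\Gamma_\Lambda$ preserves $N_0$ and acts trivially on $A_{N_0}$. This subgroup preserves the two unimodular lattices $N_0+\Z F_\pm/4d$. It therefore acts through $\mathrm{SL}_2(\Z)$ on both $\sigma$ and $4d\sigma$, that is, through $\Gamma_0(4d)$.

Thus a cover of $C_\Lambda$ of bounded degree dominates $X_0(4d)$. The gonality of $X_0(4d)$ is at least $\frac7{800}[\mathrm{SL}_2(\Z):\Gamma_0(4d)]$ by \cite{Abr96}, which proves the claim for large $d$.
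\end{proof}

\section{Counterexamples in large degree}

In this section we prove the following theorem and deduce Theorem \ref{thm:B}.

\begin{theorem}\label{thm:main}
Let $n\geq2$, and let $d$ be large in terms of $n$. Let $(X,h)$ be very general in a component of the moduli space of primitively polarised manifolds of \Kn-type of degree $2d$. If a projective manifold $Y$ of \Kn-type is $L$-equivalent to $X$, then $Y\simeq X$.
\end{theorem}

The plan is to specialise $X$ and $Y$ to manifolds with N\'eron--Severi lattice $K$, and to compare the resulting gluings by means of $\Phi$.

\subsection{Families}
Parallel transport from a Hilbert scheme equips $H^2(X,\Z)$ with the structure of a \Kn-datum. By the Torelli theorem \cite{Mar11}, a Hodge isometry which respects $\pm\theta$ and takes an ample class to an ample class comes from an isomorphism. There is a constant $M_0$, depending only on $n$, such that all walls of K\"ahler chambers are orthogonal to integral classes $v$ with $-M_0<v^2<0$ \cite{BHT15,AV15}. We call such classes \emph{short}.

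Remove from the period domain $\mathcal D$ of $T$ the hyperplanes orthogonal to short vectors of $T$. Let $\cM$ be the quotient by a sufficiently small congruence subgroup. For $j\gg0$, a short $(1,1)$-class orthogonal to $F_++jF_-$ must lie in $T$. By the Torelli theorem and the existence of fine moduli spaces with level structure \cite{And96}, each gluing $\Lambda$ defines a smooth projective family $\mathcal X_\Lambda\to\cM$. Its fibres have datum $(\Lambda,\pm\theta)$, the prescribed period, and ample class $F_++jF_-$.

\begin{lemma}\label{lem:spread}
Consider two smooth projective families over a connected smooth variety $M$. Either their very general fibres are not $L$-equivalent, or their generic fibres become $L$-equivalent over a finite extension of $\CC(M)$. In the second case, the fibres over every closed point are $L$-equivalent.
\end{lemma}

\begin{proof}
Define the families over a countable algebraically closed field $k$. A very general point gives an embedding $\overline{k(M)}\subset\CC$. An $L$-equivalence over $\CC$ is defined over a finitely generated $\overline{k(M)}$-algebra, so it specialises to one over $\overline{k(M)}$. This proves the dichotomy.

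For the last claim, choose a Zariski dense formal arc through the given point and apply the motivic volume \cite{NS19}. This is a ring homomorphism from the Grothendieck ring of the Puiseux field to that of $\CC$. It fixes $\LL$ and takes the generic fibre of a smooth proper family to the special fibre.
\end{proof}

Let $B^\circ\to\cM$ be proper, surjective and generically finite, with $B^\circ$ smooth, connected and quasi-projective. Let $B$ be a smooth projective compactification whose boundary is a divisor. We write $Z(m,t)$ for the Heegner divisor induced by $\sum v^\perp$, where $v\in t+T$ and $v^2/2=-m$.

\begin{lemma}\label{lem:NL}
There are a subspace $\cS_0\subset\cS$ of bounded codimension and a linear map $\cS_0\to\mathrm N_1(B)_\CC$, $\Theta\mapsto\gamma_\Theta$, such that $\gamma_\Theta$ is orthogonal to the boundary components and to the Hodge bundle, and $\gamma_\Theta\cdot Z(m,t)=\Theta(m,t)$ for all $(m,t)$.
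\end{lemma}

\begin{proof}
Let $\cM_0$ be the quotient of $\mathcal D$ by the stable orthogonal group of $T$. Suppose that $\sum a_{m,t}Z(m,t)$ is proportional to the Hodge class in $H^2(\cM_0,\Q)$. Since $H^1(\cM_0,\Q)=0$, a multiple of it is the divisor of a meromorphic modular form. As $T$ splits off two hyperbolic planes, this form is a Borcherds product \cite[Theorem 5.12]{Bru02}. Pairing its input with $\Theta$ and taking the residue gives $\sum a_{m,t}\Theta(m,t)=0$.

We can therefore choose, linearly in $\Theta$, a functional on $H^2(\cM_0,\CC)$ which kills the Hodge class and has value $\Theta(m,t)$ on $Z(m,t)$. By Eichler's criterion, the orbit of a primitive short vector is determined by its square and by an element of $A_T$ of order less than $M_0$. So the removed hyperplanes form a bounded number of divisors in $\cM_0$. Let $\cS_0$ be the subspace on which the functional kills these divisors.

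Their classes span the kernel of $H^2(\cM_0,\CC)\to H^2(B^\circ,\CC)$, because $B^\circ$ maps properly onto their complement. Thus for $\Theta\in\cS_0$ the functional descends to the span of the Hodge class and the $Z(m,t)$ in $\NS(B)_\CC/\langle\text{boundary}\rangle$. Extend it linearly.
\end{proof}

\subsection{The invariant of a family}

\begin{lemma}\label{lem:GW}
Let $X$ be of \Kn-type, and let $\beta\in H_2(X,\Z)$ be a Hodge class which is positive on an ample class. For isotropic $x\in H^2(X,\CC)$, the reduced genus zero invariant is
\[
\langle x,x^n,x^n\rangle^{\mathrm{red}}_\beta=(-1)^{r(\beta)}\sum_{j\mid\beta}(x\cdot\beta/j)^{2n+1}\,f\bigl(\beta^2/2j^2,\ r(\beta/j)\bigr).
\]
\end{lemma}

\begin{proof}
Suppose first that $\beta$ is primitive. By deformation invariance, the polynomial $x\mapsto\langle x,x^n,x^n\rangle^{\mathrm{red}}_\beta$ is invariant under the monodromy operators fixing $\beta$. It is therefore a polynomial in $x\cdot\beta$ and $x^2$, and for isotropic $x$ it is a multiple of $(x\cdot\beta)^{2n+1}$. The coefficient depends only on $\beta^2$ and $r(\beta)$; see \cite{Obe22}.

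To compute it, take the Hilbert scheme of an elliptic K3 surface with a section. Let $x$ be the class defining its Lagrangian fibration, and take $x\cdot\beta=1$. The coefficient then counts rational curves meeting two fibres. By \cite[Theorem 1]{Obe18}, the generating series of these counts, in the variables $q$ and $-\zeta$, is \eqref{eq:f}. This proves the primitive case.

In general we use the multiple cover formula, which holds in genus zero with three markings \cite{Obe24}. It expresses the invariant as a sum over $j\mid\beta$. The $j$-th term is $(-1)^{r(\beta)+r(\beta/j)}$ times the invariant of a primitive class with the same square and the same $r$ as $\beta/j$, the insertions being transported by an isometry. This gives the stated formula.
\end{proof}

Let $W\to B$ be a smooth projective compactification of $\mathcal X_\Lambda\times_\cM B^\circ$. The monodromy-invariant part of $H^2$ of a fibre is $K_\CC$. We extend $F_\pm$ to rational divisor classes on $W$. The numerical class $\beta$ of a curve in a fibre over $B^\circ$ is determined by its projection $\kappa\in K^*$, and we write $Q^\beta=q^\kappa$.

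\begin{proposition}\label{prop:frames}
There is a subspace of codimension at most $2$ in $\cS_0$ such that the following holds for every $V$ of bounded codimension inside it. Exactly one local factor of $QH(W)$ has a frame. Its two frames give the points
\[
\Psi_\Lambda(q_1,q_2)\qquad\text{and}\qquad\Psi_{\varrho_w\Lambda}(q_2,q_1),
\]
where $\varrho_w$ is the reflection in $w$.
\end{proposition}

\begin{proof}
The classes $o$ and $\gamma_\Theta$ come from $H^*_c(B^\circ)$. On the ideal $I$ which they generate, the quantum product therefore involves only curves in fibres over $B^\circ$, and these satisfy $c_1(W)\cdot\beta=0$. By the dimension axiom, a class of degree $2k$ raises degrees on $I$ by at least $2k$, and the terms involving $s$ raise them by more.

It follows that $H^{>0}(W)$ acts nilpotently on $I$. So $I$ lies in a single local factor, whose maximal ideal is the image of $H^{>0}(W)$. Moreover, for $x\in H^{>0}(W)$, the products $o\,x^{\star2n}$ and $\gamma_\Theta x^{\star(2n+1)}$ are multiples of the point class. They are independent of $s$ and depend only on the component of $x$ in $H^2$. We may thus assume that $s=0$ and that $x\in H^2(W)$ restricts to $\xi_1F_++\xi_2F_-$ on the fibres.

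Let $L^\bullet$ be the Leray filtration on even cohomology over $B^\circ$. The operator $\mathcal A=x\star{}-x\cup{}$ is induced by a relative correspondence. It vanishes on the cohomology of the fibres, since their ordinary Gromov--Witten invariants vanish in non-zero degree. The fibres have no odd cohomology, so $\mathcal AL^{2i}\subset L^{2i+2}$. The class $o$ kills $L^2$, and $\gamma_\Theta$ kills $L^4$. The Fujiki relation now shows that $o\,x^{\star2n}$ is a fixed non-zero multiple of $(\xi_1\xi_2)^n$. Also,
\begin{equation}\label{eq:first}
\int_W\gamma_\Theta x^{\star(2n+1)}=\int_W\gamma_\Theta x^{2n+1}+\sum_{i=0}^{2n}\sum_{\beta\neq0}\langle x,x^i,\gamma_\Theta x^{2n-i}\rangle^W_\beta\,Q^\beta.
\end{equation}

Suppose that $(\xi_1,\xi_2)=(1,0)$. Both $x-F_+$ and $F_+^{2n}$ lie in $L^2$, so the first term on the right equals $\int\gamma_\Theta F_+^{2n+1}$. We compute the other terms by the local form of the Gromov--Witten/Noether--Lefschetz correspondence \cite{MP13,Obe22}. Cap the relative virtual class with the insertions other than $\gamma_\Theta$, and push it forward to a divisor class on the base.

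A class $\beta=\kappa+v\in\Lambda^*$ with $v\neq0$ contributes a cycle supported on $v^\perp$. On a disc transverse to $v^\perp$ in $\mathcal D$, the virtual class of the family is the reduced class of the fibre. So the contribution is the reduced invariant times the pullback of $v^\perp$. A class with $v=0$ contributes a multiple of the Hodge class, which $\gamma_\Theta$ kills.

Since $F_+^{n+1}=0$ on the fibres, only $i=n$ contributes. By Lemmas \ref{lem:NL} and \ref{lem:GW}, the double sum in \eqref{eq:first} is
\[
\sum_{\substack{\kappa+t\in\Lambda^*/T\\ \kappa\cdot\omega>0}}\ \sum_{m>0}k^{2n+1}f\bigl(\kappa^2/2-m,r(\kappa+t)\bigr)\Theta(m,t)\sum_{j\geq1}(-1)^{jr(\kappa+t)}q^{j\kappa},
\]
where $\omega$ is the restriction of a general ample class on $W$. This is $D_1^{2n+1}\cF_\Theta$. Hence \eqref{eq:first} equals $y_1$ plus a constant which is linear in $\Theta$. The same holds for $F_-$ and $y_2$. We take the subspace on which both constants vanish.

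The frames are then $(\xi_1,\xi_2)$ and $(\xi_2,\xi_1)$. They give the stated points, because $\varrho_w$ interchanges $F_+$ and $F_-$.
\end{proof}

For a gluing $\Lambda$, let $\Lambda_r^\pm\subset T_\Q$ be the projection of the set
\[
\{x\in\Lambda^*:x\cdot F_\pm=0,\ r(x)=r\}.
\]

\begin{theorem}\label{thm:ranktwo}
Let $\Lambda$ and $\Lambda'$ be gluings such that the very general fibres of $\mathcal X_\Lambda$ and $\mathcal X_{\Lambda'}$ are $L$-equivalent. Then, for one choice of sign, $(\Lambda')_r^\pm=\Lambda_r^-$ for all $r$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:spread}, we can choose $B$ so that the generic fibres are $L$-equivalent over $\CC(B)$. Let $W$ and $W'$ be compactifications of the two families. Choose $V$ of codimension at most $4$ in $\cS_0$ so that Proposition \ref{prop:frames} applies to both. Its codimension in $\cS$ is bounded independently of $B$. Define $\Phi$ using $\Sigma_\Lambda$, $C_\Lambda$ and $p$ from Corollary \ref{cor:curve}. Theorem \ref{thm:Phi} gives $\Phi(W)=\Phi(W')$.

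Each frame of $W$ or $W'$ corresponds to a gluing $\Lambda''$, and its point lies over the generic point of $\Sigma_{\Lambda''}$. It is relevant exactly when $\Sigma_{\Lambda''}=\Sigma_\Lambda$. In that case $\Psi_{\Lambda''}=\Psi_\Lambda\circ\varphi$, with $\varphi$ as in Proposition \ref{prop:rigid}. Under \eqref{eq:embedding} with $\eta$ ample, $q_1$ and $q_2$ have positive $u$-adic valuation. So the frame contributes the cusp $\varphi_2(\infty)$ to $\Phi$.

Thus $\Phi(W)$ and $\Phi(W')$ are the classes of effective divisors of degree at most $2$, and the first divisor contains the cusp $\infty$. As $C_\Lambda$ has gonality greater than $2$, the divisors are equal. Hence, for $\Lambda''=\Lambda'$ or $\varrho_w\Lambda'$, we can arrange $\varphi_2(\infty)=\infty$ by composing $\varphi$ with an element of $\Gamma_\Lambda$.

The boundary component $\sigma=\infty$ corresponds to the isotropic plane $\Pi=\Q z+\Q F_-$. So the isometry $\varphi\oplus\mathrm{id}\colon\hL''\to\hL$ preserves $\Pi$. It also preserves $r$, and it induces the identity on $\Pi^\perp/\Pi=T_\Q$. Therefore $(\Lambda'')_r^-=\Lambda_r^-$ for all $r$.
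\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $T_1=T(X)=h^\perp$. Since $X$ is very general, its ring of Hodge endomorphisms is $\Z$. By \cite{Efi18} and \cite[\S2]{Mei25}, $L$-equivalence implies that $|G(X)|=|G(Y)|$, and that $[T_1]=[T(Y)]$ in the split Grothendieck group of integral Hodge structures. In particular, $Y$ has Picard rank $1$.

We first show, following \cite{Efi18,Mei24}, that $T(Y)$ is Hodge isometric to $T_1$. For each prime $\ell$, the rank modulo $\ell$ of the composition pairing
\[
\Hom(T_1,H)\times\Hom(H,T_1)\to\End(T_1)=\Z
\]
is additive in the Hodge structure $H$. It is therefore $1$ for $H=T(Y)$. Both Hom groups are then infinite cyclic, and their generators compose to $\pm1$. So $T(Y)\simeq T_1$ as Hodge structures. The two forms are positive rational multiples of each other. Neither is divisible by an integer greater than $1$, since their discriminant groups have two generators. Hence they agree.

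The ample generator $h_Y$ satisfies $|A_{T_1}|\,h_Y^2=(2n-2)|G(Y)|^2$, so $h_Y^2=2d$. Thus $X$ and $Y$ give two data $(\Lambda,\pm\theta)$ and $(\Lambda',\pm\theta')$ on overlattices of $\Z h\oplus T_1$, with the same period.

As before, the two data define families polarised by $h$. Their common base is a quotient of the period domain of $T_1$, with the hyperplanes of short vectors removed. There are only finitely many possible data, and the period of $X$ is very general. By Lemma \ref{lem:spread}, the two families have $L$-equivalent fibres at every point.

Write $T_1=U\oplus T_2$, where $U$ is a hyperbolic plane with standard basis $e_1,e_2$. Put
\[
w=e_1-de_2,\qquad\bar w=e_1+de_2,\qquad K=\Z h\oplus\Z w,\qquad T=\Z\bar w\oplus T_2.
\]
Then $\Lambda$ and $\Lambda'$ are gluings. At a very general period in $T_\CC$, the N\'eron--Severi lattice is $K$, which has no short vectors. So both families are defined there, the whole positive cone is ample, and the fibres are those of $\mathcal X_\Lambda$ and $\mathcal X_{\Lambda'}$. Theorem \ref{thm:ranktwo} therefore applies.

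Write $\Lambda=U\oplus\Lambda_2$, where $\Lambda_2$ is an overlattice of $\Z h\oplus T_2$. A vector $ae_1+be_2+jh/2d+x_2$ of $\Lambda^*$, with $x_2\in T_2^*$, is orthogonal to $F_\mp$ if and only if $b-da=\pm j$. Its projection to $T_\Q$ is then $(a\pm j/2d)\bar w+x_2$. Hence $\Lambda_r^\mp$ is the image of $\{x\in\Lambda_2^*:r(x)=r\}$ under the isometry which fixes $T_2$ and sends $h$ to $\pm\bar w$. The same holds for $\Lambda'$.

Taking $r=0$ and $r=1$ in Theorem \ref{thm:ranktwo}, we find that $(\Lambda',\pm\theta')$ is either $(\Lambda,\pm\theta)$ or its image under the reflection $\varrho_h$. Both $\mathrm{id}$ and $-\varrho_h$ are Hodge isometries fixing $h$. The Torelli theorem gives $Y\simeq X$.
\end{proof}

\subsection{Fourier--Mukai partners}

\begin{corollary}\label{cor:many}
In Theorem \ref{thm:main}, suppose that $h$ has divisibility $1$, that $8\mid d$, and that $d$ has $k$ distinct odd prime factors. Then there are $2^k$ manifolds of \Kn-type which are $D$-equivalent to $X$ and pairwise not $L$-equivalent.
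\end{corollary}

\begin{proof}
There are $2^k$ factorisations $d=\rho s'$ with $8\mid\rho$ and $\gcd(\rho,s')=1$. For each of them, put $s=s'+\rho(n-1)/4$, which is again prime to $\rho$. Let $(S,H)$ be a K3 surface of Picard rank $1$ and degree $2\rho s$. The moduli space $M$ of stable sheaves with Mukai vector $v=(\rho,H,s)$ is a K3 surface of the same degree, and there is a universal bundle $\mathcal U$ on $M\times S$. The restriction of $\mathcal U$ to $M\times\{\mathrm{pt}\}$ has primitive isotropic Mukai vector $(\rho,jH_M,j^2s)$, so $j$ is odd.

The class $H-\rho\delta/2$ on $S^{[n]}$ has square $2d$ and divisibility $1$. By Eichler's criterion and \cite{Mar11}, a parallel transport identifies $H^2(S^{[n]},\Z)$ with $\Lambda=H^2(X,\Z)$ and this class with $h$, up to a sign which plays no role below.

We use the following result of \cite{Mar24,KK23}, in the form given in \cite[\S\S1--2]{MSYZ25}. The bundle $\mathcal U$ induces a rational Hodge isometry $H^2(M^{[n]},\Q)\to H^2(S^{[n]},\Q)$ and a derived equivalence. When $S^{[n]}$ is deformed to $X$, the manifold $M^{[n]}$ deforms to some $Y_\rho$ for which this isometry remains Hodge and matches K\"ahler classes. The equivalence deforms to a twisted equivalence between $Y_\rho$ and $X$. On either side, the twist is given up to sign by the $B$-field $c_1(\mathcal U)/\rho-\delta/2$.

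The isometry fixes $\delta$. On $H^2(M,\Z)=v^\perp/\Z v$ it is, up to sign, $(a,x,b)\mapsto x-aH/\rho$. It therefore identifies $H^2(Y_\rho,\Z)$ with
\[
\Lambda_\rho=\{x-aH/\rho:x\in\Lambda,\ a\in\Z,\ x\cdot H\equiv as\!\!\pmod\rho\}.
\]
The two $B$-fields are $H/\rho-\delta/2=h/\rho$ and $\pm jH/\rho-\delta/2$. As $j$ is odd, the second is congruent to $\pm jh/\rho$ modulo $\Z\delta$. Both Brauer classes vanish, so $Y_\rho$ is $D$-equivalent to $X$.

The manifolds $Y_\rho$ are primitively polarised by $h$, and they are very general if $X$ is. By Theorem \ref{thm:main}, it remains to show that they are pairwise non-isomorphic. An isomorphism $Y_\rho\simeq Y_{\rho'}$ acts on $\Lambda_\Q$ as $\mathrm{id}$ or $-\varrho_h$. The group $\Lambda_\rho/(\Lambda_\rho\cap\Lambda)$ is cyclic of order $\rho$, so in the first case $\rho=\rho'$.

For $y=x-aH/\rho\in\Lambda_\rho$ we have $y\cdot h=-as+i\rho$ with $i\in\Z$, and hence
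\[
\varrho_h(y)=x-\frac a2\,\delta+\frac1{s'}\Bigl(\frac{a(n-1)}4-i\Bigr)h.
\]
So $4s'\varrho_h(\Lambda_\rho)\subset\Lambda$. But $4s'\Lambda_{\rho'}\not\subset\Lambda$, since $s'$ is odd and $8\mid\rho'$. The second case is therefore impossible.
\end{proof}

\begin{remark}
Each $Y_\rho$ has Picard rank $1$, degree $2d$ and divisibility $1$. Its gluing group has order $2d$, and its coarseness in the sense of \cite{Mei25} is $2n-2$. So neither invariant of \cite{Mei25} separates any two of these manifolds.
\end{remark}

\end{document}
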